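# Chern classes from symplectic homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold with a topological symplectic structure: an atlas whose transition maps are locally uniform limits of symplectic embeddings. We prove that:

(a) $M$ carries mod 3 cohomology classes obeying the identities that tie Chern classes to the Euler and Pontrjagin classes;

(b) $M$ is not a sphere of dimension $4k$.

The case $k=1$ answers Hofer's question about $S^4$. The classes are structure constants for products of rank one local systems, obtained by quantising the transition maps.

## 1. Introduction

### 1.1. Context

By the Gromov–Eliashberg theorem, a diffeomorphism which is a uniform limit of symplectomorphisms is symplectic. This motivates the following definition. A homeomorphism between open subsets of $\mathbb R^{2n}$ is *symplectic* if, near each point, it is a uniform limit of smooth symplectic embeddings. A *topological symplectic structure* on a manifold is an atlas with symplectic transition maps. Definitions that ask for global approximations are special cases of this one.

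A question attributed to Hofer asks whether $S^4$ has such a structure; see [MS, Chapter 14]. There are two classical reasons why $S^4$ is not smoothly symplectic: it has no second cohomology, and it has no almost complex structure. Both arguments differentiate the transition maps.

Symplectic homeomorphisms retain some smooth symplectic geometry [HLS, AIKL] and lose other parts [BO]. The closest earlier result on existence is due to Cristofaro-Gardiner and Zhang [CGZ]. They associate a bi-Lipschitz structure to a topological symplectic one, and so exclude certain non-smoothable four-manifolds. That obstruction vanishes for smooth manifolds. To our knowledge, no obstruction was known for any closed oriented smooth manifold of even dimension.

### 1.2. Results

**Theorem 1.1.** *For $k\ge1$, the sphere $S^{4k}$ admits no topological symplectic structure.*

This follows from a general constraint. Cohomology has coefficients in $\mathbb F=\mathbb Z/3$ throughout. Let $M$ be a closed connected topological symplectic manifold of dimension $2n$. It is oriented, since the transition maps have local degree one.

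The Thom class of the diagonal in $M^2$ restricts to the Euler class $e(M)\in H^{2n}(M)$. The cyclic group $C_3$ acts on $M^3$, and the equivariant Thom class of the diagonal in $M^3$ restricts to a class
$$e_3(M)\in H^{4n}(M\times BC_3).$$
Both classes depend only on the oriented topological manifold. Write $c\mapsto\bar c$ for the involution of $H^*(M\times BC_3)$ induced by inversion in $C_3$.

**Theorem 1.2.** *There is a class $c\in H^{2n}(M\times BC_3)$ such that*
$$c|_M=\pm e(M),\qquad c\cdot\bar c=\pm e_3(M).$$

**Corollary 1.3.** *Suppose that $M$ also has a smooth structure, not assumed to be related to the symplectic atlas, with Pontrjagin classes $p_j$. Then there are $c_i\in H^{2i}(M;\mathbb Z/3)$ with $c_0=1$, $c_n=\pm e(M)$ and*
$$\Big(\sum c_i\Big)\Big(\sum(-1)^ic_i\Big)=\sum(-1)^jp_j .$$

**Remark 1.4.** These identities say nothing about spheres of dimension $4k+2\geq 6$, which we leave open. We also do not prove that $H^2(M;\mathbb R)\neq0$.

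### 1.3. Methods of proof

Our use of rank one local systems echoes that of Porcelli and Smith [PS]. They show that a Floer-theoretic object lying over a manifold, and of rank one there, is a local system. Twisting by that local system removes the obstructions to a global comparison, and the existence of such an object constrains the tangential structure of the manifold.

We work with the graphs $\Gamma_\alpha\subset M^3\times M^3$ of the permutations $\alpha\in S_3$. In every chart these are linear Lagrangians, however irregular the transition maps are. Their local Floer complexes have rank one. The objects attached to the graphs are initially defined only locally, but they glue after twisting by these rank one local systems. We then compute one product in two ways, which constrains the tangent microbundle.

We use no theorem from [PS]. Our coefficients are a field rather than a ring spectrum, and the additional information comes from the $C_3$-symmetry. Floer complexes are modelled by Tamarkin's categories of sheaves.

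The analytic step is to let a symplectic homeomorphism act on these categories. For global Hamiltonian homeomorphisms this is due to Asano–Ike [AI] and Guillermou–Viterbo [GV]; see also Guillermou's proof of the Gromov–Eliashberg theorem [Gu]. We need a local version. Our estimate for it is a sheaf-theoretic form of the commutator trick used in [BHS].

**Remark 1.5.** For an almost complex manifold, the products we use are modelled on the Chen–Ruan product of the third symmetric power [CR, FG]. There the class $c$ is the Euler class of the obstruction bundle over an elliptic curve with an automorphism of order three. The mod 3 contradiction for spheres is in the spirit of Borel–Serre [BS]. The gluing of categories is in the spirit of Nadler–Shende [NS].

### 1.4. Sample applications

Besides the spheres in Theorem 1.1, the following admit no topological symplectic structure:

- products of spheres whose dimensions are divisible by four;
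- the quaternionic projective spaces $\mathbb{HP}^{m}$ with $m\equiv1\pmod 3$;
- the connected sums $\#_g(S^1\times S^3)$ with $g\not\equiv1\pmod 3$.

These are deduced from Theorem 1.2 in Section 2. The remaining sections prove that theorem.

## 2. Applications

### 2.1. Characteristic classes

*Proof of Corollary 1.3.* Write $H^*(BC_3)=\mathbb F[u]\otimes\Lambda(v)$, with $|u|=2$ and $|v|=1$. Inversion negates both generators. The normal bundle of the diagonal in $M^3$ is $TM\otimes\mathbb C$ twisted by a non-trivial character, so
$$e_3(M)=\pm\sum(-1)^jp_j\,u^{2n-2j}.$$
Set $v=0$, so that $c$ becomes $\sum c_iu^{n-i}$. Comparing leading terms in $c\bar c=\pm e_3(M)$ gives $c_0=\pm1$, and we may assume $c_0=1$. The remaining terms give the stated identity. Finally $c_n=c|_M=\pm e(M)$. ∎

### 2.2. Spheres and projective spaces

Suppose that $H^i(M)=0$ for all $i\equiv2\pmod4$. The odd-index $c_i$ then vanish. So $\sum c_i$ is a square root of $\sum(-1)^jp_j$ with leading term $1$. Such a square root is unique, because $2$ is invertible.

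*Proof of Theorem 1.1.* The Pontrjagin classes of $S^{4k}$ vanish, so $\sum c_i=1$. But $c_{2k}=\pm e(S^{4k})$ is non-zero, since $\chi(S^{4k})=2$. ∎

The same proof applies to a product of $r$ such spheres, whose Euler characteristic is $2^r$.

The total Pontrjagin class of $\mathbb{HP}^m$ is $(1+x)^{2m+2}(1+4x)^{-1}$, where $x$ generates $H^4$ [BH]. Hence $\sum(-1)^jp_j=(1-x)^{2m+1}$ modulo 3. If $m\equiv1\pmod3$, this is a polynomial in $x^3$, and so is its square root. Thus $c_{2m}=0$, whereas $\chi=m+1$ is non-zero modulo 3.

### 2.3. Four-manifolds

**Corollary 2.1.** *If a closed connected smooth four-manifold with $H^2(M;\mathbb Z/3)=0$ has a topological symplectic structure, then $3$ divides $\chi(M)$.*

*Proof.* By the signature theorem, $p_1=0$ modulo 3. So $2c_2=c_1^2=0$. ∎

This applies to $\#_g(S^1\times S^3)$, for which $\chi=2-2g$.

## 3. Tamarkin category recap

### 3.1. Localisations and kernels

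Our references are [KS, Ta, KSZ]. For a real vector space $Y$, let $\mathcal T(Y)$ be the $\infty$-category of sheaves of $\mathbb F$-complexes on $Y\times\mathbb R_t$ which are fixed by convolution with $\mathbb F_{[0,\infty)}$.

The *support* $\mathrm{ss}(F)\subset T^*Y$ is the closure of the set of $(y,\eta)$ such that $(y,t;\eta,1)$ lies in the microsupport of $F$ for some $t$. Objects with empty support are zero. For a linear subspace $A\subset Y$, put $\mathbf 1_A=\mathbb F_{A\times[0,\infty)}$. Its support is the conormal space $L_A=A\times A^\perp$.

The category $\mathcal T=\mathcal T(\mathrm{pt})$ is symmetric monoidal under convolution. A *linear category* means a presentable $\mathcal T$-module. Functors are module functors preserving colimits, and tensor products are over $\mathcal T$. A linear category has translations $T_a$, with natural maps $\tau_a:\mathrm{id}\to T_a$ for $a\ge0$. We write $\mathrm{Hom}$ for the complex of morphisms.

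We use the following known facts.

**(T1) Localisation** [KSZ]. For $W\subset T^*Y$ open, let $q_W:\mathcal T(Y)\to\mathcal T(W)$ be the quotient by objects whose support misses $W$. It has a fully faithful linear left adjoint. This gives a triangle $P_WF\to F\to Q_WF$, where the support of $Q_WF$ misses $W$ and $\mathrm{Hom}(P_WF,G)=\mathrm{Hom}(q_WF,q_WG)$.

**(T2) Künneth formula and kernels** [KSZ]. External product and convolution give equivalences
$$\mathcal T(W)\otimes\mathcal T(W')\simeq\mathcal T(W\times W'),\qquad \mathcal T(W^a\times W')\simeq\mathrm{Fun}(\mathcal T(W),\mathcal T(W')),$$
where $W^a$ is $W$ with its covectors negated. When discussing kernels we always negate the covectors of the source factor, and omit the superscript.

**(T3) Hamiltonian isotopies** [GKS]. A compactly supported Hamiltonian isotopy of $T^*Y$ with time-one map $f$ has an invertible kernel $K$ supported on the graph of $f$. The construction respects composition of isotopies. The functors $L_KN=K\circ N$ and $R_KN=N\circ K$ move the support of a kernel $N$ by $\mathrm{id}\times f$ and $f^{-1}\times\mathrm{id}$ respectively. Thus $\mathrm{Ad}_K=L_KR_K^{-1}$ moves supports by $f\times f$.

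**(T4) Fourier transform** [Ta]. The kernel $\mathbb F_{\{t+\langle y,\eta\rangle\ge0\}}$ gives an equivalence $\mathcal T(Y)\to\mathcal T(Y^*)$. It moves supports by the linear symplectic map exchanging base and fibre, and sends $\mathbf 1_A$ to $\mathbf 1_{A^\perp}[-\dim A]$. Its inverse is, up to shift, the transform with the opposite sign. The same holds for the transform in a direct summand of $Y$.

**(T5) The ball** [Ch, Zh, KSZ]. Let $W$ be a round open ball of radius $r$. For $0\le a<\pi r^2$, the complex $\mathrm{Hom}(\mathrm{id},T_a\,\mathrm{id})$ of natural transformations on $\mathcal T(W)$ is $\mathbb F$ in degree zero, generated by $\tau_a$.

### 3.2. Interleavings

An *$\epsilon$-interleaving* is a pair of maps $F\to T_\epsilon G$ and $G\to T_\epsilon F$ whose two composites are $\tau_{2\epsilon}$. Let $d(F,G)$ be the infimum of such $\epsilon$. Linear functors do not increase $d$. The cone of either map in an $\epsilon$-interleaving is killed by $\tau_{C\epsilon}$, for a universal constant $C$.

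**(T6) Completeness** [AI, GV]. Every Cauchy sequence for $d$ in $\mathcal T(Y)$ has a limit. By (T1), the same is true in $\mathcal T(W)$.

**Lemma 3.1.** *Suppose $d(F,G)=0$.*

1. *If $F=0$, then $G=0$.*
2. *If $\mathrm{Hom}(F,T_aF)=\mathbb F\cdot\tau_a$ for all $0\le a<a_0$, with $a_0>0$, then $F\cong G$.*

*Proof.* Every object $G$ is the colimit of the $T_{-a}G$ as $a\downarrow0$. In (1) all the transition maps vanish, so $G=0$.

For (2), take $0<a<b<a_0$ and consider
$$H^*\mathrm{Hom}(F,T_aG)\to H^*\mathrm{Hom}(F,T_bG).$$
Using interleavings, this factors through $H^*\mathrm{Hom}(F,T_{a'}F)$ for $a<a'<b$. Also a non-zero transition map for $F$ factors through it. Its image is therefore a line in degree zero.

So the tower is Mittag-Leffler as $a\downarrow0$. Its limit $\mathrm{Hom}(F,G)$ contains a morphism $j$ with $\tau_bj\ne0$ for all $b<a_0$.

Let $j_\epsilon:F\to T_\epsilon G$ be half of an $\epsilon$-interleaving, with $\epsilon$ small. Then $\tau_{2\epsilon}j$ and $\tau_\epsilon j_\epsilon$ are non-zero elements of the same line. By the octahedral axiom, the cone of $j$ is killed by $\tau_{C'\epsilon}$, with $C'$ universal. It vanishes by (1). ∎

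The next lemma is a localised form of a standard estimate, cf. [AI].

**Lemma 3.2.** *Let $\mathbf F\in\mathcal T(\mathbb R_\theta\times Y)$, and let $\nu$ be the coordinate dual to $\theta$. If $|\nu|\le\epsilon$ on $\mathrm{ss}(\mathbf F)\cap(T^*\mathbb R\times W)$, then the restrictions to fixed $\theta$ satisfy*
$$d(q_W\mathbf F_0,q_W\mathbf F_\theta)\le\epsilon|\theta|.$$

*Proof.* By (T2), after replacing $\mathbf F$ with $(\mathrm{id}\otimes P_W)\mathbf F$ we may assume $W=T^*Y$. The Fourier transform of $\mathbf F$ in $\theta$ then vanishes over $|\nu|>\epsilon$.

By Fourier inversion, $\mathbf F_\theta$ is the image of the sheaf $\mathbb F_{\{|\nu|\le\epsilon,\ t\ge\nu\theta\}}$ under a linear functor independent of $\theta$. Restriction maps give an $\epsilon|\theta|$-interleaving between this sheaf and the one for $\theta=0$. ∎

## 4. Linear models

### 4.1. Local morphisms

For $F,G\in\mathcal T(Y)$, let $\mathcal H(F,G)$ be the sheafification on $T^*Y$ of
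$$W\mapsto\mathrm{Hom}(q_WF,q_WG).$$
It is supported on $\mathrm{ss}(F)\cap\mathrm{ss}(G)$.

**Lemma 4.1.** *Let $A,A'\subset Y$ be linear subspaces, and put $\delta=\dim A'-\dim(A\cap A')$. Then*
$$\mathcal H(\mathbf 1_A,\mathbf 1_{A'})\cong\mathbb F_{L_A\cap L_{A'}}[-\delta],$$
*generated by a global morphism.*

*Proof.* Put $F=\mathbf 1_A$ and $G=\mathbf 1_{A'}$. Globally, $\mathrm{Hom}(F,G)=R\Gamma_{A\cap A'}(A';\mathbb F)=\mathbb F[-\delta]$. It suffices to show that localising to any round ball centred on $L_A\cap L_{A'}$ does not change this complex.

Translation by a point of $L_A\cap L_{A'}$ is induced by an affine map of $Y\times\mathbb R$ preserving $F$ and $G$. So we may centre the balls at $0$. Write $P_r,Q_r$ for the projectors of the ball of radius $r$. Since $F=\mathrm{colim}_rP_rF$, it is enough to prove that
$$\mathrm{Hom}(P_1F,G)\to\mathrm{Hom}(P_sF,G)\tag{4.1}$$
is an isomorphism for $0<s<1$; the other radii follow by scaling.

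The dilation $(y,t)\mapsto(\lambda y,\lambda^2t)$ preserves $F$ and $G$ and multiplies supports by $\lambda$. Let $p,h:[s,1]\times Y\times\mathbb R\to Y\times\mathbb R$ be the projection and the map $(\lambda,y,t)\mapsto(y/\lambda,t/\lambda^2)$. The restriction of $h^*P_1F$ at $\lambda$ is $P_\lambda F$.

By the microsupport estimate for proper direct images, the support of $h_*p^*Q_1F$ misses the unit ball. Hence $\mathrm{Hom}(h^*P_1F,p^*Q_1F)=0$. So the map $h^*P_1F\to h^*F=p^*F$ lifts to
$$j:h^*P_1F\to p^*P_1F.$$
At $\lambda$ this is the canonical map $P_\lambda F\to P_1F$.

Given $x:P_1F\to G[i]$, consider $p^*x\circ j:h^*P_1F\to p^*G[i]=h^*G[i]$. The functor $h^*$ is fully faithful, so this composite is $h^*x'$ for some $x'$. Restricting to $\lambda=1$ gives $x'=x$. Restricting to $\lambda=s$ shows that (4.1) is the isomorphism induced by dilation. ∎

**Lemma 4.2.** *Suppose $\dim A=\dim A'$, and let $i:L_A\cap L_{A'}\to L_A$ be the inclusion. Composition*
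$$\mathcal H(\mathbf 1_{A'},\mathbf 1_A)\otimes\mathcal H(\mathbf 1_A,\mathbf 1_{A'})\to\mathcal H(\mathbf 1_A,\mathbf 1_A)=\mathbb F_{L_A}$$
*identifies its source with $i_*i^!\mathbb F_{L_A}$. In other words, it is a Thom class.*

*Proof.* Choose a complement to $A$ in $Y$ which contains a complement to $A\cap A'$ in $A'$. Apply the Fourier transform in that summand. Up to shifts, the two objects become $\mathbf 1_{Y'}$ and $\mathbf 1_Z$, where $Y'$ is the new ambient space and $Z\subset Y'$ is a subspace.

The three sheaves in the statement are now supported on the zero section. They receive maps, compatible with composition, from the ordinary internal Hom sheaves between $\mathbb F_{Y'}$ and $\mathbb F_Z$. These maps are isomorphisms by Lemma 4.1. The composition
$$\mathcal{H}om(\mathbb F_Z,\mathbb F_{Y'})\otimes\mathcal{H}om(\mathbb F_{Y'},\mathbb F_Z)\to\mathbb F_{Y'}$$
is the counit $i_*i^!\mathbb F_{Y'}\to\mathbb F_{Y'}$. ∎

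### 4.2. Permutations

Put $X=\mathbb R^n$ and $E=T^*X$. For $\alpha\in S_3$, let $K_\alpha\in\mathcal T(X^3\times X^3)$ be the kernel which permutes the factors by $\alpha$. Its support is the graph $\Gamma_\alpha\subset E^3\times E^3$. Let $\Delta\cong E$ be the small diagonal of $E^6$.

Write $\mathcal H_{\alpha\beta}=\mathcal H(K_\alpha,K_\beta)$. Let $\ell(\alpha,\beta)\in\{0,1,2\}$ be the least number of transpositions with product $\alpha^{-1}\beta$. Then $\Gamma_\alpha\cap\Gamma_\beta$ has codimension $2n\ell(\alpha,\beta)$ in $\Gamma_\alpha$, and equals $\Delta$ when $\ell(\alpha,\beta)=2$.

**Proposition 4.3.** *The following hold.*

- **(H1)** *$\mathcal H_{\alpha\beta}$ is a rank one local system on $\Gamma_\alpha\cap\Gamma_\beta$, placed in degree $n\ell(\alpha,\beta)$. The identity morphism trivialises $\mathcal H_{\alpha\alpha}$.*
- **(H2)** *The composition $\mathcal H_{\beta\alpha}\otimes\mathcal H_{\alpha\beta}\to\mathcal H_{\alpha\alpha}$ is a Thom class for $\Gamma_\alpha\cap\Gamma_\beta\subset\Gamma_\alpha$.*
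- **(H3)** *If $\ell(\alpha,\beta)=\ell(\beta,\gamma)=1$ and $\alpha\ne\gamma$, then $\mathcal H_{\beta\gamma}\otimes\mathcal H_{\alpha\beta}\to\mathcal H_{\alpha\gamma}$ is an isomorphism.*

*Proof.* The first two statements are Lemmas 4.1 and 4.2.

In (H3), both sides are rank one local systems on $\Delta$ in degree $2n$. It suffices to show that the map is locally non-zero. Consider the fourfold composition
$$\mathcal H_{\beta\alpha}\otimes\mathcal H_{\gamma\beta}\otimes\mathcal H_{\beta\gamma}\otimes\mathcal H_{\alpha\beta}\to\mathcal H_{\alpha\alpha}.$$
The inner pair gives the Thom class of $\Gamma_\beta\cap\Gamma_\gamma$ in $\Gamma_\beta$. This submanifold meets $\Gamma_\alpha\cap\Gamma_\beta$ transversely in $\Gamma_\beta$, along $\Delta$. So the class restricts to the Thom class of $\Delta$ in $\Gamma_\alpha\cap\Gamma_\beta$.

The outer pair gives the Thom class of $\Gamma_\alpha\cap\Gamma_\beta$ in $\Gamma_\alpha$. The whole composition is therefore a Thom class of $\Delta$ in $\Gamma_\alpha$, which is locally non-zero. By associativity it factors through the map in (H3). ∎

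## 5. Quantising symplectic homeomorphisms

The kernels of smooth approximations to a symplectic homeomorphism need not converge, since they can drift in action and degree. We show that their conjugation actions do converge.

### 5.1. A rotation estimate

**Lemma 5.1.** *Let $B'\subset B\subset B''$ be concentric balls in $E$ of radii $\rho,2\rho,4\rho$. Let $g$ and $K$ be the time-one map and kernel of a compactly supported Hamiltonian isotopy. If $|g(z)-z|\le\epsilon<\rho$ on $B''$, then*
$$d\big(q_{B'\times B'}\mathrm{Ad}_K,\ q_{B'\times B'}\big)\le2\pi\rho\epsilon$$
*as functors from $\mathcal T(X\times X)$ to $\mathcal T(B'\times B')$.*

*Proof.* After a translation, the balls are centred at $0$. Let $r_\theta$ rotate the two factors of $X^2$ into one another. Its cotangent lift is generated by
$$H=\langle x_1,\xi_2\rangle-\langle x_2,\xi_1\rangle.$$

Let $\mathbf 1$ be the identity kernel. Pull back $K\boxtimes\mathbf 1$ under the submersion $(\theta,y,y')\mapsto(r_{-\theta}y,r_{-\theta}y')$, where $y,y'\in X^2$. This gives a family $\mathbf F$ with
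$$\mathbf F_0=K\boxtimes\mathbf 1,\qquad\mathbf F_{\pi/2}=\mathbf 1\boxtimes K.$$

At a point $(\theta,\nu;w,w')$ of its support, $(r_{-\theta}w,r_{-\theta}w')$ lies on the graph of $g\times\mathrm{id}$, and $\nu=\pm(H(w')-H(w))$. The function $H$ is rotation invariant and linear in $(x_1,\xi_1)$. Hence $|\nu|\le4\rho\epsilon$ whenever $|w|<4\rho$. By Lemma 3.2, the kernels $K\boxtimes\mathbf 1$ and $\mathbf 1\boxtimes K$ have distance at most $2\pi\rho\epsilon$ after localising to $B^4$.

Write these two kernels as
$$K(x_1,x_1')\,\mathbf 1(x_2,x_2'),\qquad\mathbf 1(x_1,x_1')\,K(x_2,x_2').$$
Now regard them as functors from sheaves in the variables $(x_2',x_1)$ to sheaves in the variables $(x_2,x_1')$. They become $L_K$ and $R_K$. The localisation to $B^4$ becomes localisation of both source and target to $B\times B$.

We have $g(B')\subset B$. By degree theory, also $B'\subset g(B)$. So by (T3), both $q_{B'\times B'}L_K$ and $q_{B'\times B'}R_K$ factor through $q_{B\times B}$. Their distance is therefore at most $2\pi\rho\epsilon$. Precomposing with $R_K^{-1}$ proves the lemma. ∎

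### 5.2. Admissible functors

Let $\phi$ be a symplectic homeomorphism defined near $z\in E$, and put $\hat\phi=\phi\times\phi$.

An *approximation* at $z$ is a sequence of compactly supported Hamiltonian isotopies whose time-one maps $f_m$ converge uniformly to $\phi$ near $z$. Approximations exist, because a symplectic embedding of a ball agrees on any smaller ball with such a time-one map [Sc]. By degree theory, $f_m^{-1}\to\phi^{-1}$ uniformly near $\phi(z)$. Write $\mathrm{Ad}_m$ for conjugation by the $m$-th kernel.

Consider families of linear functors
$$\Phi:\mathcal T(W)\to\mathcal T(\hat\phi W),$$
compatible with localisation, where $W$ runs over the open subsets of a neighbourhood of $(z,z)$.

**Definition 5.2.** $\Phi$ is *admissible at $z$* if, for some approximation and some neighbourhood $S$ of $\hat\phi(z,z)$,
$$d\big(q_S\mathrm{Ad}_m,\ \Phi\,q_{\hat\phi^{-1}S}\big)\to0 .$$

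**Proposition 5.3.**

1. *There is a family $\Phi$ which is admissible at every point near $z$.*
2. *Composites of admissible families are admissible.*
3. *Near $(z,z)$, an admissible family is an equivalence with admissible inverse, and is unique up to isomorphism.*
4. *Near the corresponding diagonal points, $\Phi(\mathbf 1)\cong\mathbf 1$ and $\Phi^{\otimes3}(K_\alpha)\cong K_\alpha$ for all $\alpha\in S_3$.*

*Proof.* (1) The maps $f_lf_m^{-1}$ tend uniformly to the identity near $\phi(z)$ as $l,m\to\infty$. By Lemma 5.1, the functors $q_S\mathrm{Ad}_m$ form a Cauchy sequence for small $S$. Let $\Theta$ be a limit, which exists by (T2) and (T6).

Suppose $\hat\phi W\subset S$ and $q_WN=0$. If $W'$ is relatively compact in $\hat\phi W$, then $q_{W'}\mathrm{Ad}_mN=0$ for large $m$. By Lemma 3.1(1), $\Theta N$ vanishes on $W'$, and hence on $\hat\phi W$. So $\Theta$ descends to the required family.

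(2) Let $\Psi$ be admissible for a second homeomorphism, with approximation $h_m$ and conjugations $\mathrm{Ad}'_m$. For a sufficiently small target neighbourhood $S'$ and large $m$, we can write $q_{S'}\mathrm{Ad}'_m=\Psi_mq_S$.

Precomposition with $q_S$ is fully faithful, so $\Psi_m$ converges to the localisation of $\Psi$. Thus $q_{S'}\mathrm{Ad}'_m\mathrm{Ad}_m=\Psi_mq_S\mathrm{Ad}_m$ converges to the localisation of $\Psi\Phi$. This proves admissibility, with approximation $h_mf_m$.

(3) First suppose $\phi=\mathrm{id}$. By Lemma 5.1, an admissible family has distance zero from the identity functor on a small round ball. It is isomorphic to the identity there, by (T5) and Lemma 3.1(2).

In general, (2) now shows that any admissible family for $\phi^{-1}$ is a two-sided inverse to any admissible family for $\phi$. This gives both claims.

(4) Conjugation by the third external power of a kernel fixes $K_\alpha$. Passing to the limit, $\Phi^{\otimes3}(K_\alpha)$ has distance zero from $K_\alpha$ in $\mathcal T(W\times W)$, where $W\subset E^3$ is a small round ball centred at $(\phi z,\phi z,\phi z)$.

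Since $K_\alpha$ is the kernel of an autoequivalence of $\mathcal T(W)$, (T5) gives the hypothesis of Lemma 3.1(2). The argument for $\mathbf 1$ is the same. ∎

## 6. Rank one local systems

Let $M$ be as in Theorem 1.2. From now on, $\Delta\cong M$ is the small diagonal in $M^6$, and $\Gamma_\alpha\subset M^3\times M^3$ is the graph of $\alpha$. The group $S_3$ acts simultaneously on the two copies of $M^3$, conjugating the labels of the graphs.

We use two standard facts about sheaves of spaces [Lu, §§7.1.5, 7.2]. A presheaf on $M$ with contractible stalks has contractible sheafification. A section of the restriction of a sheaf to a closed subset of a paracompact space extends to a neighbourhood.

### 6.1. Gluing the categories

A *pointed system* on an open set $U\subset M$ is a presheaf $\mathcal D$ of linear categories on $U\times U$, together with an object of $\mathcal D(U\times U)$. A chart $\kappa:U\to E$ gives the system
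$$\mathcal D_\kappa(W)=\mathcal T\big((\kappa\times\kappa)W\big),$$
pointed by $\mathbf 1$.

Let $\mathfrak P(U)$ be the following $\infty$-groupoid. Its objects are the charts of the atlas defined on all of $U$. Its morphisms are the pointed equivalences $\mathcal D_\kappa\to\mathcal D_{\kappa'}$ which are admissible for $\kappa'\kappa^{-1}$ at every point. By Proposition 5.3, $\mathfrak P$ is a presheaf of spaces.

**Lemma 6.1.** *The stalks of $\mathfrak P$ are contractible.*

*Proof.* They are non-empty, so it suffices to show that the morphism spaces are contractible. First forget the pointing. By Proposition 5.3, the space of germs of admissible equivalences is non-empty and connected.

Each category in a system is a localisation of the largest one. So the loop space of this space of germs consists of germs of automorphisms of the identity functor. By (T2) and Lemma 4.1, it is the discrete group $\mathbb F^\times$.

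The germs of isomorphisms $\Phi(\mathbf 1)\cong\mathbf 1$ form a discrete $\mathbb F^\times$-torsor, by Proposition 5.3(4) and Lemma 4.1. The loop space acts on this torsor by scalars, hence freely and transitively. The space of pointed germs is therefore contractible. ∎

A pointed system determines a presheaf
$$W_1\times W_2\times W_3\mapsto\mathcal D(W_1)\otimes\mathcal D(W_2)\otimes\mathcal D(W_3)$$
on the basis of product open sets in $(U\times U)^3=U^3\times U^3$. Its sheafification is an $S_3$-equivariant sheaf of $\mathbb F$-linear $\infty$-categories. It has an invariant object $K_1$, the third tensor power of the pointing.

This construction is natural in $U$. It defines a map from $\mathfrak P$ to the sheaf on $M$ of germs along $\Delta$ of such equivariant data. By Lemma 6.1, we obtain an equivariant sheaf of categories $\mathfrak S$ on a neighbourhood of $\Delta$, with an invariant object $K_1$.

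By (T2), each chart locally identifies $\mathfrak S$ with the model of Section 4.2. Two such identifications differ locally by $\Phi^{\otimes3}$, with $\Phi$ admissible.

### 6.2. Identifying the obstruction

By Proposition 5.3(4), the local isomorphism class of $K_\alpha$ in $\mathfrak S$ is well defined along $\Delta$. Its automorphism sheaf is $\mathbb F^\times$, by (H1). The local representatives therefore form an $\mathbb F^\times$-gerbe over $M$, which obstructs the existence of a global object.

Each local representative $K$ determines a rank one local system
$$\xi_K=\mathcal H(K_1,K)|_\Delta\,[n\ell(1,\alpha)].$$
Automorphisms of $K$ act on $\xi_K$ by the corresponding scalars.

### 6.3. Killing the obstruction

We twist each representative by $\xi_K^{-1}$, so that the two ambiguities cancel. Formally, let $\mathfrak N_\alpha$ be the sheaf on $M$ of pairs $(K,y)$, where $K$ is a germ of a representative and $y$ trivialises $\xi_K$.

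The group $\mathbb F^\times$ acts freely and transitively on the trivialisations. So $\mathfrak N_\alpha$ has contractible stalks, and hence a contractible space of global sections. For $\alpha=1$, the object $K_1$ with its identity morphism is such a section.

The group $S_3$ permutes the sheaves $\mathfrak N_\alpha$ by conjugation. By contractibility, the resulting family of objects is equivariant. The spaces of representatives are $1$-truncated, so the family and its equivariant structure extend to a neighbourhood of $\Delta$. Shrinking this neighbourhood, we obtain the following.

**Proposition 6.2.** *On an invariant neighbourhood of $\Delta\subset M^6$ there are complexes of sheaves $\mathcal H_{\alpha\beta}$, for $\alpha,\beta\in S_3$, with unital and associative compositions. This structure is $S_3$-equivariant, with $S_3$ conjugating the labels. It satisfies (H1)–(H3), and each local system $\mathcal H_{1\alpha}|_\Delta$ is trivial.*

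*Proof.* Take the morphism sheaves between the glued objects. Properties (H1)–(H3) are local, so they follow from Proposition 4.3. The last statement holds by construction. ∎

## 7. The characteristic class

Fix a $3$-cycle $\sigma$ and a transposition $\iota$. Then $\iota$ is at distance $1$ from each of $1,\sigma,\sigma^2$, and those three elements are at mutual distance $2$.

### 7.1. Construction

By (H3) and Proposition 6.2, the local systems $\mathcal H_{\iota\sigma}$ and $\mathcal H_{\iota\sigma^2}$ are trivial along $\Delta$. By (H2) and the orientation of $M$, so are $\mathcal H_{\sigma\iota}$ and $\mathcal H_{\sigma^2\iota}$. A second use of (H3) shows that $\mathcal H_{\sigma\sigma^2}$ and $\mathcal H_{\sigma^2\sigma}$ are trivial.

The subgroup $C_3$ fixes the labels $1,\sigma,\sigma^2$, and it has no non-trivial character over $\mathbb F$. So in the $C_3$-equivariant derived category,
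$$\mathcal H_{1\sigma}\cong\mathcal H_{1\sigma^2}\cong\mathcal H_{\sigma\sigma^2}\cong\mathcal H_{\sigma^2\sigma}\cong\mathbb F_\Delta[-2n],$$
with each isomorphism unique up to sign. The composition
$$\mathcal H_{\sigma\sigma^2}\otimes\mathcal H_{1\sigma}\to\mathcal H_{1\sigma^2}\tag{7.1}$$
is therefore a class $c\in H^{2n}_{C_3}(M)=H^{2n}(M\times BC_3)$.

Conjugation by $\iota$ exchanges $\sigma$ with $\sigma^2$ and inverts $C_3$. Hence the composition
$$\mathcal H_{\sigma^2\sigma}\otimes\mathcal H_{1\sigma^2}\to\mathcal H_{1\sigma}\tag{7.2}$$
is the class $\pm\bar c$.

### 7.2. The equivariant identity

Consider the equivariant triple composition
$$\mathcal H_{\sigma^2\sigma}\otimes\mathcal H_{\sigma\sigma^2}\otimes\mathcal H_{1\sigma}\to\mathcal H_{1\sigma}.$$
Composing the two right-hand factors first gives $\pm c\bar c$, by (7.1) and (7.2).

Composing the two left-hand factors first gives a morphism $\mathbb F_\Delta[-4n]\to\mathbb F_{\Gamma_\sigma}$. By (H2), it is a local generator of the cohomology supported on $\Delta$. It is therefore, up to sign, the equivariant Thom class of $\Delta$ in $\Gamma_\sigma\cong M^3$. This class acts on $\mathcal H_{1\sigma}=\mathbb F_\Delta[-2n]$ through its restriction to $\Delta$, which is $e_3(M)$. Associativity gives
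$$c\bar c=\pm e_3(M).$$

### 7.3. The Euler class

Now forget the equivariance. By (H3), applied to the triples $(1,\iota,\sigma)$ and $(\sigma,\iota,\sigma^2)$, the map (7.1) is identified with the fourfold composition
$$\mathcal H_{\iota\sigma^2}\otimes\mathcal H_{\sigma\iota}\otimes\mathcal H_{\iota\sigma}\otimes\mathcal H_{1\iota}\to\mathcal H_{1\sigma^2}.$$

By (H2), the inner pair gives the Thom class of $\Gamma_\iota\cap\Gamma_\sigma$ in $\Gamma_\iota\cong M^3$. This is the locus where two specified coordinates agree, so its Thom class restricts on $\Delta$ to $\pm e(M)$. By (H3) for the triple $(1,\iota,\sigma^2)$, the outer pair composes to an isomorphism. Therefore
$$c|_M=\pm e(M).$$
Together with Section 7.2, this proves Theorem 1.2. ∎
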